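\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{questions}{Questions}

\begin{document}
\title{Irrational coefficients can make extended formulations exponentially smaller}
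\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The extension complexity $\xc(P)$ of a polytope $P$ is the least number of inequalities in a linear system whose solution set projects onto $P$. For a rational polytope, $\xc_\Q(P)$ is the same minimum over rational systems. We construct rational polytopes with $\xc(P)\le s$ and $\xc_\Q(P)\ge 2^{s^\gamma}$, where $\gamma>0$ is an absolute constant. Their dimension and the encoding length of their vertices are at most $s$. This answers in a strong form a question recorded by Aprile, Averkov, Di Summa and Hojny. We prove the same gap between the real and the rational non-negative rank of integer matrices, which shows that the quantitative Cohen--Rothblum problem has no polynomial or quasi-polynomial solution. Both lower bounds persist over number fields of exponentially large degree.
\end{abstract}

\section{Introduction}

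Many polytopes with exponentially many facets become tractable once auxiliary variables are allowed. An \emph{extended formulation} of a polytope $P$ is a system of linear equations and inequalities whose solution set has $P$ as a coordinate projection. The \emph{extension complexity} $\xc(P)$ is the least number of inequalities in such a system. If the coefficients must lie in a subfield $\F\subseteq\R$, we write $\xc_\F(P)$. By Yannakakis' theorem \cite{Yan}, these quantities are governed by the \emph{non-negative rank} $\rk^+_\F(M)$, the least number of non-negative rank-one matrices over $\F$ that sum to a given matrix $M$.

The polytopes of discrete optimization are rational, and so are the systems that one hands to a solver. The definition of $\xc(P)$, however, allows all real numbers. For integer programs without auxiliary variables, Aprile, Averkov, Di Summa and Hojny \cite{AADH} discovered that irrational coefficients can save inequalities. They noted that the first of the following questions is open. The second asks whether the notion of a compact linear program depends on the field. The third is the quantitative form of a problem of Cohen and Rothblum \cite{CR}; see also \cite[Problem~1]{Dag}.

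\begin{questions}
Let $P$ be a rational polytope and $M$ a non-negative rational matrix.
\begin{enumerate}[label=(Q\arabic*)]
\item Is $\xc_\Q(P)=\xc(P)$?
\item Is $\xc_\Q(P)$ bounded by a polynomial in $\xc(P)$?
\item Is $\rk^+_\Q(M)$ bounded by a polynomial in $\rk^+_\R(M)$?
\end{enumerate}
\end{questions}

All three answers are negative. Our main result concerns polytopes.

\begin{theorem}\label{thm:polytope}
There is $\gamma>0$ such that, for every large enough $s$, there is a rational polytope $P$ in dimension at most $s$, with vertices of encoding length at most $s$, that satisfies
\[
\xc(P)\le s\qquad\text{and}\qquad \xc_\F(P)\ge \frac{2^{s^\gamma}}{[\F:\Q]}
\]
for every number field $\F\subset\R$. In particular, $\xc_\Q(P)\ge2^{s^\gamma}$.
\end{theorem}

A polytope with $\xc(P)\le s$ has at most $2^s$ vertices, so a rational one satisfies $\xc_\Q(P)\le2^s$. The gap in Theorem~\ref{thm:polytope} is therefore the largest possible, up to the value of $\gamma$. The polytopes are built from matrices with small integer entries.

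\begin{theorem}\label{thm:matrix}
There is $\gamma>0$ such that, for every large enough $s$, some matrix $M$ with entries in $\{0,1,\dots,s\}$ satisfies $\rk^+_\R(M)\le s$ and $\rk^+_\F(M)\ge2^{s^\gamma}/[\F:\Q]$ for every number field $\F\subset\R$.
\end{theorem}

After a discussion of earlier work (Section~\ref{sec:lit}) and of our conventions (Section~\ref{sec:not}), Section~\ref{sec:constr} gives the constructions. It reduces both theorems to a single lower bound, Theorem~\ref{thm:core}, and explains our strategy for that bound. Section~\ref{sec:proof} carries the strategy out, and Section~\ref{sec:outlook} collects open problems.

\subsection{Related Literature}\label{sec:lit}

Kaibel and Weltge \cite{KW} asked whether irrational coefficients reduce the relaxation complexity of a finite set $X\subset\Z^d$, that is, the least number of facets of a polyhedron whose set of integer points is $X$. For the vertices of the standard simplex, rational polyhedra need $d+1$ facets. In \cite{AADH} this was lowered to $O(d/\sqrt{\log d})$ over $\R$, and Averkov, Keil and Weltge \cite{AKW} reached the optimal order $\log d$. In that model rationality never costs more than $d+1$ additional inequalities \cite{KW}. Theorem~\ref{thm:polytope} shows that nothing similar holds for extended formulations.

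Chistikov, Kiefer, Maru\v{s}i\'c, Shirmohammadi and Worrell \cite{CKMSW} and Shitov \cite{Sh1} found rational matrices with $\rk^+_\Q>\rk^+_\R$. The universality theorems of Shitov \cite{Sh2} and of Dobbins, Holmsen and Miltzow \cite{DHM} show that factorizations and nested polytopes of exactly optimal size can require complicated algebraic numbers. These arguments use the rigidity of optimal solutions. To our knowledge, the published separations establish only a constant ratio between the two ranks, and they do not treat extension complexity. We have to exclude factorizations that are exponentially larger than the optimum.

Several of our tools have precedents. Making a matrix non-negative by adding indicators of rectangles is in the spirit of Hrube\v{s} \cite{Hru}. The subspaces in Section~\ref{sec:poly} are a variant of span programs \cite{KaW}, combined by Shamir's threshold scheme \cite{Sha}. Lemma~\ref{lem:local} is inspired by the lifting theorem of Pitassi and Robere \cite{PR}. Its proof uses the density-restoring partition of \cite{GPW} and a full range lemma as in \cite{LMMPZ}. Section~\ref{sec:sym} uses the symmetrization of Minsky and Papert \cite{MP}. Identities that hold up to small rank are studied in \cite{AP,KY}, and our graded lattices are a discrete form of the $p$-adic norms of \cite{GI}. We prove the versions that we need.

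\subsection{Notation and Terminology}\label{sec:not}

We write $[k]=\{1,\dots,k\}$ and $\Z_N=\Z/N\Z$. The indicator of a set $c$ is $\one_c$, the unit vectors are $e_i$, and $f\otimes g$ is the matrix with entries $f(i)g(j)$. Orthogonality refers to the bilinear form $u^\top v$, also over $\mathbb C$. Random choices are uniform.

All objects depend on one large integer $\ell$. Asymptotic notation refers to $\ell\to\infty$ and is uniform in all other data. We fix a prime $N$ with $2^{\ell-1}<N<2^\ell$ and put
\[
\theta=2^{1/N},\quad K=\Q(\theta),\quad n=\ell^3,\quad
\Omega=\{(x_0,\dots,x_n)\in\{0,\dots,N-1\}^{n+1}:x_0=0\}.
\]

We use two standard facts on extended formulations. First, polytopes $P_i$ satisfy $\xc(\conv\bigcup_iP_i)\le\sum_i(\xc(P_i)+1)$ \cite{Bal}. Second, let $S$ be the matrix of slacks of finitely many rational points of $P$ in finitely many rational valid inequalities. Then
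\begin{equation}\label{eq:yan}
\rk^+_\F(S)\le\xc_\F(P)+1.
\end{equation}
This is the easy direction of \cite{Yan}: lift the points over $\F$, and apply Farkas' lemma over $\F$ to the inequalities.

\section{The Zero-Pattern Approach}\label{sec:constr}

In a non-negative factorization, each summand vanishes wherever the sum does. Our lower bounds use non-negativity only in this way. For a set $Z$ of matrix positions, a \emph{$Z$-term} over $\F$ is a matrix $f\otimes g$ that vanishes on $Z$, where $f$ and $g$ take values in $\F$. Let $\rk_\F(D,Z)$ be the least number of $Z$-terms over $\F$ with sum $D$.

\begin{obs}\label{obs:descent}
If $D$ is rational and $\F$ is a number field, then $\rk_\Q(D,Z)\le[\F:\Q]\rk_\F(D,Z)$.
\end{obs}
\begin{proof}
Take a $\Q$-basis $(\beta_i)$ of $\F$ and a $\Q$-linear map $\phi\colon\F\to\Q$ with $\phi(1)=1$. Applied entrywise, $\phi$ fixes $D$. If $f=\sum_i\beta_if_i$ with rational $f_i$, it sends a $Z$-term $f\otimes g$ to the sum of the rational $Z$-terms $f_i\otimes\phi(\beta_ig)$.
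\end{proof}

\subsection{The Counterexample for Matrices}

For each $v\in\{0,\dots,n\}$, take two \emph{clusters} $v^+$ and $v^-$ of $4\ell$ points each, all clusters being disjoint. A \emph{block} is a set of points of one of three kinds:
\begin{itemize}
\item a \emph{single}: one point;
\item a \emph{loop}: one point of $v^+$ and one point of $v^-$;
\item a \emph{link}: one point of $u^\pm$ and $2^\kappa$ points of $v^\mp$, where $u\ne v$ and $\kappa\in\{0,1\}$.
\end{itemize}
The \emph{type} of a block records its number of points in each cluster. Exchanging all signs gives the \emph{opposite} type. For $x,y\in\Omega$, the blocks \emph{admissible at $(x,y)$} are the loops, the singles in $0^+$ or $0^-$, and the links with
\[
x_u-y_u=x_v-y_v+\kappa N.
\]
Admissibility depends only on the type, and it is shared by opposite types. A \emph{matching} is a set of disjoint blocks. It is admissible if all its blocks are, and \emph{perfect} if it covers all points.

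We encode a perfect matching by a vector $z\in\{0,1\}^\nu$. For each block $e$, a bit $z_e$ tells whether $e$ is used. For each point $p$, list the blocks containing it as $e(p,1),\dots,e(p,k)$. For $0<j<k$, a further bit $z_{p,j}$ tells whether one of the first $j$ of them is used. With the constants $z_{p,0}=0$ and $z_{p,k}=1$, the affine functions
\[
\epsilon_{p,j}(z)=z_{e(p,j)}+z_{p,j-1}-z_{p,j}\qquad(j\in[k])
\]
vanish on all codes of perfect matchings. We have $\ell<\nu\le\poly(\ell)$. Put $q=\nu^6$ and
\[
\xi(z)=\sum_{p\in0^+}z_{\{p\}}-\sum_{p\in0^-}z_{\{p\}}.
\]

Our matrix has a row for each $\bar a=(a,x)\in[q]^\nu\times\Omega$. It has a column for each $\bar b=(b,y)$, where $y\in\Omega$ and $b$ is a $\nu$-tuple of maps $b_i\colon[q]\to\{0,1\}$. With $b(a)=(b_i(a_i))_{i\in[\nu]}$, define
\begin{align*}
D(\bar a,\bar b)&=\xi(b(a)),\\
Z&=\{(\bar a,\bar b): b(a)\text{ encodes a perfect matching admissible at }(x,y)\}.
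\end{align*}

\begin{prop}\label{prop:upper}
We have $D=\sum_{k=1}^rf_k\otimes g_k$ for $r\le\poly(\ell)$ $Z$-terms over $K$. Here $|g_k|=O(1)$, and each non-zero value of $f_k$ is a power $\theta^j$ with $j\in\{0,\dots,3N\}$.
\end{prop}
\begin{proof}
Give each $p\in v^\pm$ the weight $\omega(p)=\pm\theta^{x_v-y_v}$, and let $\omega(e)=\sum_{p\in e}\omega(p)$. The total weight is zero, and $\sum_j\epsilon_{p,j}(z)=\sum_{e\ni p}z_e-1$. Hence, for all $z$,
\begin{equation}\label{eq:weights}
\xi(z)=\sum_{p,j}\omega(p)\epsilon_{p,j}(z)-\sum_e\omega(e)z_e,
\end{equation}
where the last sum omits the singles in $0^\pm$. Substitute $z=b(a)$. Admissible links have weight zero, so every summand vanishes on $Z$.

A summand $\omega(p)\epsilon_{p,j}$ reads at most three coordinates of $a$. Splitting the rows according to their values gives at most $q^3$ $Z$-terms. Singles are treated in the same way, and loops contribute nothing. For a link,
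\[
\omega(e)=\pm\theta^{x_v-y_u-N}(\theta^h-\theta^{h'}),\qquad h=x_u-x_v+N,\quad h'=y_u-y_v+(\kappa+1)N.
\]
Here $0<h<2N$ and $0<h'<3N$, and admissibility means $h=h'$. Let $h_j,h'_j$ be the binary digits, and put $h_{<j}=\sum_{i<j}2^ih_i$ and $h'_{>j}=\sum_{i>j}2^ih'_i$. Changing one digit at a time gives
\[
\theta^h-\theta^{h'}=\sum_{j=0}^{\ell+1}\theta^{h_{<j}}\theta^{h'_{>j}}(\theta^{2^j}-1)\bigl(h_j(1-h'_j)-(1-h_j)h'_j\bigr).
\]
This is a sum of $2\ell+4$ products of a function of $x$ and a function of $y$, each of which vanishes when $h=h'$. Splitting the rows according to $a_e$, we write $\omega(e)b_e(a_e)$ as a sum of $(2\ell+4)q$ $Z$-terms. Placing all signs and constants in the column factors gives the stated values.
\end{proof}

Over the rationals there is no short decomposition.

\begin{theorem}\label{thm:core}
For large $\ell$, we have $\rk_\Q(D,Z)\ge\sqrt N/4$.
\end{theorem}

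The proof is given in Section~\ref{sec:proof}. For the rest of this section, we fix the terms of Proposition~\ref{prop:upper}. Let $f'_k$ and $g'_k$ be the indicators of the supports of $f_k$ and $g_k$. Then $R=\sum_kf'_k\otimes g'_k$ is a sum of $r$ rational $Z$-terms.

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Let the integer $L=O(1)$ bound all $|f_k|$ and $|g_k|$. The integer matrix
\[
M=D+L^2R=\frac12\sum_{k=1}^r\Bigl((Lf'_k+f_k)\otimes(Lg'_k+g_k)+(Lf'_k-f_k)\otimes(Lg'_k-g_k)\Bigr)
\]
is non-negative and non-zero, has entries $O(r)$, and satisfies $\rk^+_\R(M)\le2r$. It vanishes on $Z$, so each of its non-negative factorizations consists of $Z$-terms. By Observation~\ref{obs:descent} and Theorem~\ref{thm:core},
\[
(r+1)\rk^+_\F(M)\ge\rk^+_\F(M)+r\ge\rk_\F(D,Z)\ge\frac{\sqrt N}{4[\F:\Q]}.
\]
It remains to take $\ell=\lfloor s^{2\gamma}\rfloor$ with a small enough constant $\gamma>0$.
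\end{proof}

\subsection{Extension of the Counterexample to Polytopes}\label{sec:poly}

The factorization of $M$ only yields a small formulation of some irrational polyhedron between two rational ones. To obtain a rational polytope, we first extract a family of rational subspaces.

Let $m=8\ell q$. We have $D(\bar a,\bar b)=\alpha(\bar a)^\top\beta(\bar b)$ for vectors $\alpha(\bar a)\in\{0,1\}^m$ and $\beta(\bar b)\in\{0,\pm1\}^m$. Their coordinates are the pairs $(e,i)$ of a single $e$ in $0^\pm$ and $i\in[q]$. There $\alpha$ indicates whether $a_e=i$, and $\beta$ equals $\pm b_e(i)$. Write $f(\bar a)=(f_k(\bar a))_{k\in[r]}$, and define $g(\bar b)$ likewise.

\begin{lemma}\label{lem:subspaces}
There are subspaces $A(c)\subseteq\Q^m$, increasing in $c\subseteq[r]$, whose orthogonal projectors $\Pi_c$ have encoding length $\poly(\ell)$ and for which the following holds.
\begin{enumerate}[label=(\alph*)]
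\item $\alpha(\bar a)\in A(\supp f(\bar a))$, and $\beta(\bar b)\perp A(c)$ whenever $c\cap\supp g(\bar b)=\emptyset$.
\item There are a set $I$ of size $\poly(\ell)$, whose elements carry labels from $[r]$, and matrices $F_c,G_c\in\R^{I\times m}$ with entries bounded by $2^{\poly(\ell)}$ such that
\begin{equation}\label{eq:FG}
(\mathrm{Id}-\Pi_{c'})\Pi_c=G_{c'}^\top F_c\qquad\text{for all }c,c'\subseteq[r].
\end{equation}
The rows of $F_c$ with labels outside $c$ vanish, as do the rows of $G_c$ with labels in $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The subspaces.} Let $\zeta$ be a primitive $N$th root of unity and $\tilde K=K(\zeta)\subset\mathbb C$. This field is Galois over $\Q$. As $\theta$ and $\zeta$ have coprime degrees, it has an automorphism $\sigma$ with $\sigma\zeta=\zeta$ and $\sigma\theta=\zeta\theta$. Let $W$ be the $\tilde K$-span of all vectors $(\alpha(\bar a),f(\bar a))$, and put
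\[
A_0(c)=\{w:(w,f)\in W\text{ for some $f$ with }\supp f\subseteq c\},\qquad A(c)=A_0(c)\cap\Q^m.
\]
Since $\beta(\bar b)^\top w=g(\bar b)^\top f$ on $W$, part (a) holds.

The Galois conjugates of $A_0(c)$ are the spaces $\sigma^jA_0(c)$. Their intersection is Galois invariant, so it is the span of $A(c)$. The spaces $U_j=\bigcap_{i=0}^j\sigma^iA_0(c)$ satisfy $U_{j+1}=U_j\cap\sigma U_j$. They decrease strictly until they are $\sigma$-invariant, so $U_m$ is already the full intersection. Put
\[
W'=\{(w,f^0,\dots,f^m):(w,f^j)\in\sigma^jW\text{ for all }j\},
\]
and give the coordinate $f^j_k$ the label $k$. Then $w$ lies in the span of $A(c)$ if and only if $(w,f)\in W'$ for some $f$ supported on labels in $c$.

\emph{The identity.} For $c\subseteq[r]$ and $i\in[m]$, consider the linear system
\[
(w,f)\in W',\qquad(e_i-w,-g)\in W'^\perp,
\]
where $f$ is supported on labels in $c$ and $g$ on the other labels. Every solution has $w\in\spn A(c)$ and $e_i-w\perp A(c)$, that is, $w=\Pi_ce_i$. A solution exists. Indeed, the functional $(w,f)\mapsto(e_i-\Pi_ce_i)^\top w$ on $W'$ vanishes when $f$ is supported on labels in $c$, so it is a combination of the remaining coordinates of $f$. Taking the solutions $f$ and $g$ as $i$th columns, we get matrices $F^0_c,G^0_c$ over $\tilde K$ that satisfy \eqref{eq:FG} and have the required zero rows.

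\emph{The size of the entries.} Call an algebraic integer \emph{small} if all its conjugates have modulus at most $2^{\poly(\ell)}$. By Proposition~\ref{prop:upper}, $W$ has a basis with small entries. By Cramer's rule, so do $W^\perp$, $W'^\perp$ and $W'$. One more application of Cramer's rule lets us choose the solutions so that the entries of $\Pi_c,F^0_c,G^0_c$ have small numerators and a common small denominator $\delta_c\ne0$. Let $2\le H\le2^{\poly(\ell)}$ bound the conjugates of all these integers. If an entry of $\Pi_c$ has reduced denominator $k$, then $\delta_c/k$ is a non-zero algebraic integer by B\'ezout's identity. Hence $k\le H$, which bounds the encoding length of $\Pi_c$.

Call an automorphism $\tau$ of $\tilde K$ \emph{bad} for $c$ if $|\tau\delta_c|<H^{-9}$. Since $\prod_\tau|\tau\delta_c|\ge1$, at most one tenth of the automorphisms are bad. By Hoeffding's inequality, the probability that more than $2r$ out of $4r+1$ random ones are bad is at most $e^{-1.28r}<2^{-r}$. So we can fix $\tau_1,\dots,\tau_{4r+1}$ such that, for every $c$, at most $2r$ are bad. Let $\phi_c(X)=\prod(1-X/j)$, the product being over the $j$ that are bad for $c$. Let $\lambda_{c,j}$ be the Lagrange coefficients, supported on $2r+1$ of the other indices, with $\sum_j\lambda_{c,j}\phi(j)=\phi(0)$ for all polynomials $\phi$ of degree at most $2r$.

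Stack the matrices $\phi_c(j)\tau_jF^0_c$ to form $F_c$, and the matrices $\lambda_{c,j}\tau_jG^0_c$ to form $G_c$. The bad indices contribute zeros, so all entries are bounded by $2^{\poly(\ell)}$. Identity \eqref{eq:FG} persists, because its left side is rational and $\sum_j\lambda_{c',j}\phi_c(j)=1$. To make the matrices real, replace $F_c$ by the stack of $\operatorname{Re}F_c$ and $\operatorname{Im}F_c$, and $G_c$ by the stack of $\operatorname{Re}G_c$ and $-\operatorname{Im}G_c$.
\end{proof}

Let the positive integer $C\le2^{\poly(\ell)}$ bound the entries of all $F_c$ and $G_c$. Put $C_1=m|I|C^2$ and $\Lambda=4mrC_1$. Our polytope is
\[
P=\conv\bigl\{(\one_c,\pm\Lambda^{|c|}\Pi_ce_i):c\subseteq[r],\ i\in[m]\bigr\}\subset\R^r\times\R^m.
\]
Its vertices are rational and have encoding length $\poly(\ell)$. By definition,
\begin{equation}\label{eq:ball}
(\one_c,w)\in P\quad\text{whenever }\Pi_cw=w\text{ and }\|w\|_1\le\Lambda^{|c|}.
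\end{equation}
We will describe each level $|c|=j$ only approximately. The higher levels are so much wider that they absorb the error.

\begin{prop}\label{prop:xc}
We have $\xc(P)\le\poly(\ell)$.
\end{prop}
\begin{proof}
For $0\le j\le r$ and $i\in[m]$, let $Q_{j,i}$ consist of the points $(p,w,f,g)$ in the affine hull of the points $(\one_c,\Pi_ce_i,F_ce_i,G_ce_i)$, $|c|=j$, that satisfy
\[
p\in[0,1]^r,\qquad|f_h|\le Cp_k,\qquad|g_h|\le C(1-p_k)\qquad\text{for all $h\in I$, $k$ being the label of $h$}.
\]
The points that generate the affine hull satisfy these $2r+4|I|$ inequalities. By \eqref{eq:FG} and its transpose, the equations $(\mathrm{Id}-\Pi_c)w=G_c^\top f$ and $\Pi_c(e_i-w)=F_c^\top g$ hold on $Q_{j,i}$ for \emph{every} $c\subseteq[r]$. Therefore
\begin{equation}\label{eq:near}
\|(\mathrm{Id}-\Pi_c)w\|_2\le C_1\max_{k\notin c}p_k,\qquad\|\Pi_c(e_i-w)\|_2\le C_1\max_{k\in c}(1-p_k),
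\end{equation}
where an empty maximum is zero. We claim that $(p,\pm\Lambda^jw)\in P$ for every point of $Q_{j,i}$. Then $P$ is the convex hull of $2m(r+1)$ linear images of the polytopes $Q_{j,i}$, and the proposition follows.

By sorting the coordinates of $p$, write it as a convex combination $\sum_{l=0}^r\lambda_l\one_{c_l}$, where $c_0\subset\dots\subset c_r$ and $|c_l|=l$. Let $\eta_l=\sum_{l'\ge l}\lambda_{l'}$. For $c=c_l$, the maxima in \eqref{eq:near} are $\eta_{l+1}$ and $1-\eta_l$. From $\sum_ll\lambda_l=\sum_kp_k=j$ we get
\[
1-\eta_j\le\sum_{l<j}(j-l)\lambda_l=\sum_{l>j}(l-j)\lambda_l\le r\eta_{j+1},
\]
and hence $1-\lambda_j\le(r+1)\eta_{j+1}$. Since $w=\Pi_{c_r}w$, we can write
\[
w=\lambda_j\Pi_{c_j}e_i+\sum_{l\ge j}u_l,\qquad u_j=\Pi_{c_j}(w-\lambda_je_i),\quad u_l=\Pi_{c_l}(\mathrm{Id}-\Pi_{c_{l-1}})w\quad(l>j).
\]
By \eqref{eq:near}, $\|u_j\|_2\le3rC_1\eta_{j+1}$ and $\|u_l\|_2\le C_1\eta_l$ for $l>j$. With the convention $0/0=0$, put
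\[
w_l=\frac{u_j}{\eta_{j+1}}+\sum_{j<l'\le l}\frac{u_{l'}}{\eta_{l'}}\quad(l>j),\qquad w_j=\Pi_{c_j}e_i,\qquad w_l=0\quad(l<j).
\]
Then $w=\sum_l\lambda_lw_l$. For $l>j$ we have $\Pi_{c_l}w_l=w_l$ and $\|w_l\|_1\le\Lambda$. So all points $(\one_{c_l},\pm\Lambda^jw_l)$ lie in $P$, by definition for $l=j$ and by \eqref{eq:ball} otherwise. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
By Lemma~\ref{lem:subspaces}(a) and \eqref{eq:ball}, $P$ contains the points $(\one_{\supp f(\bar a)},\alpha(\bar a)/m)$. For a large enough integer $L$, the inequalities
\[
L\sum_{k\in\supp g(\bar b)}p_k+m\,\beta(\bar b)^\top w\ge0
\]
are valid for $P$: at a generator of $P$ where the first term vanishes, the second vanishes too, by Lemma~\ref{lem:subspaces}(a). The matrix of slacks is $LR+D$, which vanishes on $Z$. By \eqref{eq:yan},
\[
\xc_\F(P)+1+r\ge\rk_\F(D,Z)\ge\frac{\sqrt N}{4[\F:\Q]}.
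\]
Together with Proposition~\ref{prop:xc}, the choice $\ell=\lfloor s^{2\gamma}\rfloor$ for small $\gamma>0$ gives the theorem.
\end{proof}

\subsection{The Core Steps of the Lower Bound}

The decomposition over $K$ uses the rank-one matrices $w_v(x,y)=\theta^{x_v-y_v}$. They obey rational relations:
\begin{equation}\label{eq:rel}
w_u(x,y)=2^\kappa w_v(x,y)\quad\text{whenever}\quad x_u-y_u=x_v-y_v+\kappa N,\ \kappa\in\Z.
\end{equation}
Only $\kappa\in\{0,\pm1\}$ can occur. We show that a short rational decomposition would contain a rational substitute for these matrices, and that no such substitute exists. There are four steps.
\begin{enumerate}[label=(S\arabic*)]
\item \textbf{Localize:} turn each $Z$-term into a combination of functions of few bits of $z$.
\item \textbf{Symmetrize:} derive rational matrices $w_v$ of low rank that satisfy \eqref{eq:rel}.
\item \textbf{Transport:} compare their factorizations. This gives rational matrices that multiply like the powers of $\theta$, up to errors of small rank.
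\item \textbf{Count:} show by a $2$-adic argument that these matrices have order at least $\sqrt N/4$.
\end{enumerate}
Without errors, the last step would follow from the irreducibility of $X^N-2$. Errors of small rank, however, do not survive a product of $N$ factors. Our argument only ever compares three matrices at a time.

\section{The Proof of Theorem~\ref{thm:core}}\label{sec:proof}

From now on, $f_k$ and $g_k$ denote arbitrary rational functions on the rows and columns, unrelated to those of Proposition~\ref{prop:upper}.

\subsection{Localize: Replacing Terms by Subcubes}

A \emph{subcube of codimension $j$} is a subset of $\{0,1\}^\nu$ obtained by fixing $j$ coordinates.

\begin{lemma}\label{lem:local}
Let $f_1,\dots,f_t\colon[q]^\nu\to\Q$ with $t\le2^\ell$. For a $1-o(1)$ fraction of all $b$, there are functions $\mu_z\colon[q]^\nu\to\Q$, $z\in\{0,1\}^\nu$, with the following properties.
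\begin{enumerate}[label=(\alph*)]
\item $\mu_z$ is supported on $\{a:b(a)=z\}$, and $\sum_a\mu_z(a)=1$.
\item Each function $z\mapsto\sum_a\mu_z(a)f_k(a)$ is a rational linear combination of indicators of subcubes that have codimension at most $2\ell$ and are contained in $b(\supp f_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{A partition.} We remove \emph{pieces} from $\supp f_k$ as long as the remaining set $X$ has at least $2^{-2\ell}q^\nu$ elements. Choose an inclusion-maximal $I\subseteq[\nu]$ for which some set $Y=\{a\in X:a_I=a^*\}$ satisfies $|Y|\ge q^{-|I|/2}|X|$, and remove this piece $Y$. Since $|Y|\le q^{\nu-|I|}$, we have $q^{|I|/2}\le2^{2\ell}$. Hence $|I|\le\ell$ and $|Y|\ge2^{-4\ell}q^\nu$. Over all $k$ there are at most $2^{5\ell}$ pieces, and the union $X^*$ of the final remainders has at most $2^{-\ell}q^\nu$ elements. By maximality, fixing a further set $J$ of coordinates retains at most a fraction $q^{-|J|/2}$ of $Y$.

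\emph{Images of pieces.} We claim that, with probability $1-o(1)$ over $b$, each $b(Y)$ is the whole subcube given by $z_i=b_i(a^*_i)$, $i\in I$. We use Janson's inequality \cite[Theorem~2.18]{JLR}. It states that a binomial random set contains no member of a given family with probability at most $\exp(-\lambda^2/\Delta)$. Here $\lambda$ is the expected number of members contained, and $\Delta$ is the expected number of ordered pairs of intersecting, possibly equal, members contained.

Fix bits $z_i$ for $i\notin I$. Take the random set $\{(i,j):i\notin I,\ b_i(j)=z_i\}$ and the members $\{(i,a_i):i\notin I\}$ for $a\in Y$. Grouping pairs by the set $J$ on which they agree, we get
\[
\Delta/\lambda^2\le\sum_{J\ne\emptyset}2^{|J|}q^{-|J|/2}\le(1+2\nu^{-3})^\nu-1\le4\nu^{-2}.
\]
So the claim fails with probability at most $2^{5\ell+\nu}e^{-\nu^2/4}=o(1)$.

\emph{The functions $\mu_z$.} For a piece $Y$ of $\supp f_k$, write $f_Y=f_k\one_Y$. Let $V$ be the space of rational functions on $[q]^\nu$ spanned by
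\begin{itemize}
\item the functions supported on $X^*$,
\item the functions that are independent of some coordinate, and
\item the products $f_Y\phi$, where $\phi$ is independent of some $\ell$ coordinates.
\end{itemize}
Then $\dim V/q^\nu\le2^{-\ell}+\nu/q+2^{5\ell}(\nu/q)^\ell=o(1)$. Let $\chi_b(a)=\prod_i(-1)^{b_i(a_i)}$. We have $\E_b\,\chi_b\chi_b^\top=\mathrm{Id}$, so the projection of $\chi_b$ onto $V$ has expected squared length $\dim V$. As $\|\chi_b\|_2^2=q^\nu$, the probability that $\chi_b\in V$ is $o(1)$.

Fix $b$ for which the claim holds and $\chi_b\notin V$. Choose a rational $\mu\perp V$ with $\mu^\top\chi_b=1$, and put
\[
\mu_z(a)=\mu(a)\prod_{i=1}^\nu\bigl((-1)^{b_i(a_i)}+(-1)^{z_i}\bigr).
\]
This vanishes unless $b(a)=z$. In the expanded product, the coefficient of $\prod_{i\in J}(-1)^{z_i}$ is independent of $a_J$. Since $\mu\perp V$, only $J=\emptyset$ contributes to $\sum_a\mu_z(a)$, which gives (a). For the same reason, only sets with $|J|<\ell$ contribute to $\sum_a\mu_z(a)f_Y(a)$. This function of $z$ is therefore a polynomial of degree less than $\ell$. It vanishes outside the subcube $b(Y)$, so it equals its product with $\one_{b(Y)}$. Hence it is a combination of indicators of subcubes of $b(Y)$ of codimension at most $2\ell$. As $\mu$ vanishes on $X^*$, summing over the pieces gives (b).
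\end{proof}

\subsection{Symmetrize: Recovering the Weights}\label{sec:sym}

\begin{prop}\label{prop:weights}
Suppose that $t=\rk_\Q(D,Z)\le N$. Then there are $X\subseteq\Omega$ with $|X|\ge\frac34|\Omega|$ and matrices $w_1,\dots,w_n\in\Q^{X\times X}$ of rank at most $t$ that satisfy \eqref{eq:rel} and $w_v(x,x)=1$.
\end{prop}
\begin{proof}
Write $D=\sum_{k=1}^tf_k\otimes g_k$ with rational $Z$-terms. Apply Lemma~\ref{lem:local} to the functions $f_k(\cdot,x)$ for each $x\in\Omega$. By averaging, one $b$ works for all $x$ in a set $X$ of the stated size. Fix this $b$. Summing over $a$ with the weights $\mu_z$ gives
\[
\xi(z)=\sum_k\hat f_{k,x}(z)\,g_k(b,y)\qquad(x,y\in X),
\]
where $\hat f_{k,x}$ has the form in Lemma~\ref{lem:local}(b). If $g_k(b,y)\ne0$, then the subcubes in $\hat f_{k,x}$ contain no code of a perfect matching admissible at $(x,y)$, because $f_k\otimes g_k$ vanishes on $Z$.

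Now let $z$ be the code of a perfect matching $\cM$. Each bit of $z$ is determined by the block that covers one specified point. So membership in a subcube of codimension at most $2\ell$ is determined by the blocks that cover a set of at most $2\ell$ points. The indicator of the subcube is thus a sum of indicators of events $\cN\subseteq\cM$, where $\cN$ is a matching with at most $2\ell$ blocks, all of whose perfect extensions lie in the subcube.

An admissible $\cN$ of this size has an admissible perfect extension. To find one, add a block of the opposite type for each block of $\cN$. This uses equally many points of $v^+$ and $v^-$, and at most $4\ell$ of each. Then cover the remaining points by loops. We conclude that
\begin{equation}\label{eq:juntas}
\xi(\cM)=\sum_{\cN\subseteq\cM,\ |\cN|\le2\ell}C_\cN(x,y)
\end{equation}
for all perfect $\cM$, where $C_\cN(x,y)=0$ if $\cN$ is admissible at $(x,y)$. Moreover, every row $C_\cN(x,\cdot)$ lies in the rational span of the $t$ functions $g_k(b,\cdot)$.

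Average \eqref{eq:juntas} over the permutations of the points that preserve the clusters. They act transitively on the matchings with given numbers $\mathbf k=(k_\tau)$ of blocks of each type $\tau$. Let $C_{\mathbf k}$ be the mean of $C_\cN$ over these matchings. If $\cM$ has $\cM_\tau$ blocks of type $\tau$, then
\begin{equation}\label{eq:sym}
\xi(\cM)=\sum_{\mathbf k}C_{\mathbf k}(x,y)\prod_\tau\binom{\cM_\tau}{k_\tau},\qquad\text{where }\sum_\tau k_\tau\le2\ell.
\end{equation}

Consider one of the following lists of types, and let $\eta_\tau$ be the multiplicity of $\tau$ in it:
\begin{enumerate}[label=(\roman*)]
\item a single in $v^+$ and a single in $v^-$;
\item a link with one point in $u^+$ and $2^\kappa$ points in $v^-$, a single in $u^-$, and $2^\kappa$ singles in $v^+$.
\end{enumerate}
For $j=0,\dots,2\ell$, some perfect matching consists of $j$ copies of the list and of loops. The numbers of loops are affine in $j$. So both sides of \eqref{eq:sym} are polynomials in $j$ of degree at most $2\ell$, and they coincide. We compare the coefficients of $j$.

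On the left we get $\sum_\tau\eta_\tau\xi_\tau$, where $\xi_\tau=\pm1$ for the singles in $0^\pm$ and $\xi_\tau=0$ otherwise. On the right, the terms in which $\mathbf k$ contains only loops vanish by admissibility. Terms with two different non-loop types are divisible by $j^2$. The coefficient is therefore $\sum_\tau\eta_\tau R_\tau(x,y)$, where
\[
R_\tau=\sum_{\mathbf k}\frac{(-1)^{k_\tau-1}}{k_\tau}\,C_{\mathbf k}\prod_{\text{loop types }\tau'}\binom{4\ell}{k_{\tau'}}
\]
and the sum is over the $\mathbf k$ whose unique non-loop type is $\tau$. The matrix $R_\tau$ does not depend on the list, has rank at most $t$, and vanishes wherever $\tau$ is admissible.

Put $E_\tau=\xi_\tau-R_\tau$, so that $\sum_\tau\eta_\tau E_\tau=0$ for every list. Let $w_v$ be $E_\tau$ for the single in $v^+$. Then $w_0=1$, and $\rank w_v\le t$ for $v\ge1$. By list (i), the single in $v^-$ has $E_\tau=-w_v$. List (ii) then gives $w_u=2^\kappa w_v$ wherever the link is admissible. This is \eqref{eq:rel}, the case $\kappa=-1$ following by exchanging $u$ and $v$. In particular, $w_v(x,x)=w_0(x,x)=1$.
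\end{proof}

\subsection{Transport: Comparing the Factorizations}

A \emph{triangle} consists of distinct $u,v,u'\in[n]$ and of $h,h'\in\Z_N$. Its \emph{cell} is
\[
\{x\in\Omega:x_u-x_v\equiv h,\ x_v-x_{u'}\equiv h'\pmod N\}.
\]
The next lemma says that a robustly spanning family of vectors loses little dimension on a random cell. Put $\delta=1/(4nN)$.

\begin{lemma}\label{lem:span}
Let $X\subseteq\Omega$ and $\phi\colon X\to\Q^\rho$ with $1\le\rho\le N$. Suppose that, for every proper subspace $U$, at least $\delta|\Omega|$ elements $x\in X$ satisfy $\phi(x)\notin U$. If $C$ is the cell of a random triangle with one prescribed corner, then $\E\dim\spn\phi(X\cap C)\ge(1-o(1))\rho$.
\end{lemma}
\begin{proof}
Let $v$ be the prescribed corner. Then $C$ fixes two random differences $x_u-x_v\bmod N$ to independent random values. Fix a proper subspace $U$. For non-empty $Y\subseteq X\setminus\phi^{-1}(U)$, let $d(Y)\in[N]$ be the dimension of $\spn\phi(Y)$ modulo $U$. Choose $Y$ to minimize $d(Y)|Y|^{-\eta}$, where $\eta=\ell^{-3/2}$. Comparison with $X\setminus\phi^{-1}(U)$ gives
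\[
|Y|\ge N^{-1/\eta}\delta|\Omega|=2^{-O(\ell^{5/2})}|\Omega|.
\]
For random $x\in Y$, the joint entropy of the $n-1$ differences is thus within $O(\ell^{5/2})$ of its maximum. Split the differences randomly into pairs, with at most one left over. By subadditivity and $n=\ell^3$, the entropy of a random pair is on average within $O(\ell^{-1/2})$ of its maximum. By Pinsker's inequality, its average total variation distance from the uniform distribution is $o(1)$. Hence $|Y\cap C|\ge|Y|/(2N^2)$ with probability $1-o(1)$. In that event, minimality gives
\[
d(Y\cap C)\ge(2N^2)^{-\eta}d(Y)=(1-o(1))d(Y).
\]

Start with $U=0$, and repeatedly replace $U$ by $U+\spn\phi(Y)$ until $U=\Q^\rho$. The numbers $d(Y)$ from all rounds add up to $\rho$. The numbers $d(Y\cap C)$, with $d(\emptyset)=0$, add up to at most $\dim\spn\phi(X\cap C)$. Taking expectations proves the lemma.
\end{proof}

Since $\theta^N=2$, the set $\theta^{-h}\mathrm{GL}_d(\Q)$ depends only on $h\in\Z_N$. A \emph{transport system} of order $d\ge1$ is a family of matrices
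\[
T^h_{uv}\in\theta^{-h}\mathrm{GL}_d(\Q)\quad(u\ne v\in[n],\ h\in\Z_N)\qquad\text{with}\quad T^{-h}_{vu}=(T^h_{uv})^{-1}.
\]
Its \emph{defect} is the mean of $\rank(T^h_{uv}T^{h'}_{vu'}-T^{h+h'}_{uu'})$ over all triangles.

\begin{prop}\label{prop:transport}
Matrices as in Proposition~\ref{prop:weights} yield a transport system of order $d\le t$ and defect $o(d)$.
\end{prop}
\begin{proof}
As long as the rank of some $w_v$ on $X\times X$ can be lowered by deleting at most $\delta|\Omega|$ elements of $X$, delete them. This happens at most $nN$ times, so $X$ stays non-empty. The final ranks $\rho_v$ lie in $[t]$, since $w_v(x,x)=1$. Write $w_v(x,y)=\phi_v(x)^\top\psi_v(y)$ with $\phi_v,\psi_v\colon X\to\Q^{\rho_v}$. As no further deletion is possible, Lemma~\ref{lem:span} applies to all these maps. Let $\bar\rho$ be the mean of the $\rho_v$.

For an \emph{edge} $e=(u,v,h)$ with $u\ne v$ and $0\le h<N$, let $X_e=\{x\in X:x_u-x_v\equiv h\}$. Let $\Delta_e$ be the sum of the codimensions of the spans of $\phi_u(X_e)$, $\phi_v(X_e)$, $\psi_u(X_e)$ and $\psi_v(X_e)$. The set $X_e$ contains $X\cap C$ for the cell $C$ of any triangle with edge $e$. So $\E\Delta_e=o(\bar\rho)$ by Lemma~\ref{lem:span}.

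For $x\in X_e$, write $x_u-x_v=h+\kappa(x)N$, and put
\[
\Gamma_e=\spn\{(\phi_u(x),2^{\kappa(x)}\phi_v(x)):x\in X_e\}.
\]
By \eqref{eq:rel}, $\Gamma_e$ is orthogonal to the span of the vectors $(\psi_u(y),-2^{-\kappa(y)}\psi_v(y))$, $y\in X_e$. Both spaces have dimension at least $\max(\rho_u,\rho_v)-\Delta_e$. Consequently,
\[
\dim\Gamma_e\le\min(\rho_u,\rho_v)+\Delta_e\qquad\text{and}\qquad|\rho_u-\rho_v|\le2\Delta_e.
\]
By averaging, one of the ranks, say $d$, satisfies $\E_v|\rho_v-d|=o(\bar\rho)$. In particular, $d=(1+o(1))\bar\rho$.

Delete coordinates or append zeros so that each $\phi_v$ maps to $\Q^d$, and redefine $\Gamma_e$ accordingly. Put $s_e=\Delta_e+|\rho_u-d|+|\rho_v-d|$, so that $\E s_e=o(d)$. Now $\dim\Gamma_e\le d+s_e$, and both projections of $\Gamma_e$ to $\Q^d$ have rank at least $d-s_e$. They are therefore both injective on a generic subspace of $\Gamma_e$ of dimension $\max(d-s_e,0)$. So some $T\in\mathrm{GL}_d(\Q)$ satisfies $p=Tp'$ for all $(p,p')$ in this subspace, and the map $(p,p')\mapsto p-Tp'$ has rank at most $2s_e$ on $\Gamma_e$.

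Put $T^h_{uv}=\theta^{-h}T$ and $\Phi_v(x)=\theta^{-x_v}\phi_v(x)$. The \emph{error vectors}
\[
\Phi_u(x)-T^h_{uv}\Phi_v(x)=\theta^{-x_u}\bigl(\phi_u(x)-2^{\kappa(x)}T\phi_v(x)\bigr),\qquad x\in X_e,
\]
span a $K$-space of dimension at most $2s_e$. We make this choice for $u<v$ and use the inverses for $u>v$, which preserves the bound.

Finally, let $x\in X\cap C$, where $C$ is the cell of a triangle. Omitting superscripts and the argument $x$, we have
\[
(T_{uv}T_{vu'}-T_{uu'})\Phi_{u'}=(\Phi_u-T_{uu'}\Phi_{u'})-(\Phi_u-T_{uv}\Phi_v)-T_{uv}(\Phi_v-T_{vu'}\Phi_{u'}).
\]
As $x$ varies, the right side spans a space of expected dimension $o(d)$. By Lemma~\ref{lem:span}, the vectors $\Phi_{u'}(x)$ span a subspace of $K^d$ of expected codimension $o(d)$. Hence the defect is $o(d)$.
\end{proof}

\subsection{Count: Finding a 2-adic Obstruction}

Let $\Z_{(2)}$ be the ring of rationals with odd denominator, and let $\mathcal O=\Z_{(2)}[\theta]$. Since $X^N-2$ is an Eisenstein polynomial, $\mathcal O$ is a discrete valuation ring with maximal ideal $\theta\mathcal O$ and residue field $\F_2$. A \emph{lattice} is a finitely generated $\mathcal O$-submodule of $K^d$ of rank $d$. For lattices $L$ and $M$, put
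\begin{gather*}
\bar L=\theta^{-1}L/L\cong\F_2^d,\qquad J(L,M)=\text{the image of $\theta^{-1}L\cap M$ in $\bar L$},\\
\dist(L,M)=\operatorname{length}\bigl(L/(L\cap M)\bigr)+\operatorname{length}\bigl(M/(L\cap M)\bigr).
\end{gather*}
One may think of $J(L,M)$ as the space of directions in which $M$ sticks out of $L$. These constructions commute with the action of $\mathrm{GL}_d(K)$.

Rationality enters through the grading $K^d=\bigoplus_{j\in\Z_N}\theta^j\Q^d$. A lattice is \emph{graded} if it is the sum of its intersections with these summands. An example is $\mathcal O^d$. Sums and intersections of graded lattices are graded. For graded $L$, the space $\bar L$ inherits the grading. The set $\Sigma(L)\subseteq\Z_N$ of degrees that occur in $\bar L$ has at most $d$ elements. If $T\in\theta^{-h}\mathrm{GL}_d(\Q)$, then $TL$ is graded and
\begin{equation}\label{eq:shift}
\Sigma(TL)=\Sigma(L)-h.
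\end{equation}

\begin{lemma}\label{lem:lattice}
Let $L,M,M'$ be lattices.
\begin{enumerate}[label=(\alph*)]
\item $\dim J(L,M)+\dim J(M,L)\le d$.
\item For $L'=L+(\theta^{-1}L\cap M')$, we have
\[
\dist(L',M)-\dist(L,M)=\dim J(L,M')-2\dim\bigl(J(L,M')\cap J(L,M)\bigr).
\]
\item For $T,T'\in\mathrm{GL}_d(K)$, the space $J(L,TM)\cap J(L,T'M)$ has codimension at most $\rank(T-T')$ in $J(L,TM)$.
\item If $M_1,M_2,M_3$ are graded lattices with pairwise disjoint sets $\Sigma(M_i)$, then
\[
\sum_{i=1}^3\dim\bigcap_{j\ne i}J(M_i,M_j)\ge d.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By the elementary divisor theorem, $L$ has a basis $(b_i)$ such that $(\theta^{k_i}b_i)$ is a basis of $M$ for some $k_i\in\Z$. The two dimensions count the negative and the positive $k_i$.

(b) The difference is the length of $L'/L=J(L,M')$ minus twice the length of $(L'\cap M)/(L\cap M)$. The latter module is the image of $L'\cap M$ in $\bar L$, which is $(L'/L)\cap J(L,M)$.

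(c) Let $M_0=T(M\cap\ker(T-T'))$. Both spaces contain the image of $\theta^{-1}L\cap M_0$. The quotient $(\theta^{-1}L\cap TM)/(\theta^{-1}L\cap M_0)$ embeds into $TM/M_0$, which is free of rank $\rank(T-T')$. So the quotient is generated by that many elements.

(d) Let $M_0=M_1\cap M_2\cap M_3$. The natural maps $\bar M_0\to\bar M_i$ preserve degrees, and their kernels have trivial intersection. Thus $\bar M_0=E_1\oplus E_2\oplus E_3$, where $E_i$ is the part with degrees in $\Sigma(M_i)$. For $j\ne i$, the space $E_i$ maps to zero in $\bar M_j$. Its elements are therefore represented by vectors lying in both lattices $M_j$, $j\ne i$, and it maps injectively to $\bar M_i$. So $E_i$ embeds into $\bigcap_{j\ne i}J(M_i,M_j)$.
\end{proof}

We now choose one lattice for each $v\in[n]$ so that they are as compatible as possible. Optimality will make the average sum in (d) at most about $3d/4$. Hence the sets $\Sigma$ must often intersect, which forces them to be large.

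\begin{prop}\label{prop:count}
For large $\ell$, a transport system of order $d$ and defect $o(d)$ satisfies $d\ge\sqrt N/4$.
\end{prop}
\begin{proof}
Choose graded lattices $L_1,\dots,L_n$ that minimize the non-negative integer
\[
\sum_{u\ne v}\sum_{h\in\Z_N}\dist(L_u,T^h_{uv}L_v).
\]
The summands for $(u,v,h)$ and $(v,u,-h)$ are equal. So each $L_u$ minimizes $\E_{v,h}\dist(L,T^h_{uv}L_v)$ among graded lattices $L$, where $v$ ranges over $[n]\setminus\{u\}$. Write $J^h_{uv}=J(L_u,T^h_{uv}L_v)$. Lemma~\ref{lem:lattice}(b), applied with the graded lattice $M'=T^{h'}_{uu'}L_{u'}$, gives
\[
2\,\E_{v,h}\dim(J^h_{uv}\cap J^{h'}_{uu'})\le\dim J^{h'}_{uu'}\qquad\text{for all }u'\ne u\text{ and }h'.
\]
By Lemma~\ref{lem:lattice}(a), $\dim J^{h'}_{uu'}+\dim J^{-h'}_{u'u}\le d$, so the right side has mean at most $d/2$. Let $\iota$ be the mean of $\dim(J^h_{uv}\cap J^{h'}_{uu'})$ over distinct $u,v,u'$ and all $h,h'$. Discarding the terms with $v=u'$, we obtain
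\begin{equation}\label{eq:quarter}
\iota\le\frac{n-1}{n-2}\cdot\frac d4.
\end{equation}

For a random triangle, put $M_1=L_u$, $M_2=T^h_{uv}L_v$ and $M_3=T^{h+h'}_{uu'}L_{u'}$. Each of $h$, $h'$ and $h+h'$ is uniform in $\Z_N$. By \eqref{eq:shift}, the three sets $\Sigma(M_i)$ are pairwise disjoint with probability at least $1-3d^2/N$. In that event, the sum in Lemma~\ref{lem:lattice}(d) is at least $d$.

The first summand has mean $\iota$. After applying $T^{-h}_{vu}$, the second summand becomes
\[
\dim\bigl(J^{-h}_{vu}\cap J(L_v,T^{-h}_{vu}T^{h+h'}_{uu'}L_{u'})\bigr).
\]
By Lemma~\ref{lem:lattice}(c), this exceeds $\dim(J^{-h}_{vu}\cap J^{h'}_{vu'})$ by at most $\rank(T^h_{uv}T^{h'}_{vu'}-T^{h+h'}_{uu'})$. So its mean is at most $\iota+o(d)$. The same holds for the third summand after applying $T^{-h-h'}_{u'u}$, because $T_{u'u}T_{uv}-T_{u'v}=T_{u'u}(T_{uv}T_{vu'}-T_{uu'})T_{u'v}$. With \eqref{eq:quarter}, we get
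\[
\Bigl(1-\frac{3d^2}N\Bigr)d\le3\iota+o(d)\le\Bigl(\frac34+o(1)\Bigr)d.
\]
Hence $d^2\ge(\frac1{12}-o(1))N$, which is at least $N/16$ for large $\ell$.
\end{proof}

\subsection{Combining the Four Steps}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $t=\rk_\Q(D,Z)$. We may assume that $t\le N$. Proposition~\ref{prop:weights} gives rational matrices of rank at most $t$ that satisfy \eqref{eq:rel}. Proposition~\ref{prop:transport} turns them into a transport system of order $d\le t$ and defect $o(d)$. By Proposition~\ref{prop:count}, $t\ge d\ge\sqrt N/4$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:polytope} and~\ref{thm:matrix}.

\section{Outlook}\label{sec:outlook}

Our results leave the following problems open.
\begin{enumerate}[label=(P\arabic*)]
\item \emph{Decide whether $\xc_\Q(P)$ is polynomially bounded in $\xc(P)$ for $0/1$ polytopes.} Our matrices have small entries, but the passage to polytopes uses levels of exponentially growing width.
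\item \emph{Determine the supremum of the admissible exponents $\gamma$.} For polytopes it is at most $1$. We have not tried to optimize our value. In particular, we do not know whether $\xc_\Q(P)=2^{\Omega(\xc(P))}$ can occur.
\item \emph{Determine the largest gap in fixed dimension.} The dimension of our polytopes grows polynomially with their extension complexity.
\item \emph{Find the corresponding gap for semidefinite formulations.} Our lower bound starts from rank-one summands that respect the zero pattern, and semidefinite factorizations do not provide these.
\end{enumerate}

\end{document}
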